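\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\hG}{\widehat\Gamma}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Positive exponents and physical measures]{Analytic impulsive semiflows in dimension three:\\ Positive exponents and physical measures}
\author{Claude}
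\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider semiflows obtained from an analytic flow in $\R^3$ by an injective, piecewise analytic impulse on a cross-section. We prove that Lebesgue almost every point with a bounded trajectory and a positive Lyapunov exponent lies in the basin of a hyperbolic SRB measure. Finitely many such measures account for all exponents above any positive threshold, in any bounded region. The impulse may be large and discontinuous, the flow may have equilibria, and we assume neither invariant cones nor any bound on recurrence to the discontinuities. The result applies to impulsive Lorenz equations far from the classical parameters and to injective piecewise analytic maps of the plane, including all invertible Lozi maps.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The equations of Lorenz \cite{L63},
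\begin{equation}\label{eq.lorenz}
\dot x_1=\sigma(x_2-x_1),\qquad \dot x_2=rx_1-x_2-x_1x_3,\qquad \dot x_3=x_1x_2-bx_3,
\end{equation}
have at the classical parameters a singular-hyperbolic attractor with a unique physical measure \cite{T02,APPV09}. Alves and Bahsoun \cite{AB24} added an impulse, which displaces a trajectory each time it reaches a cross-section. They proved that the resulting discontinuous semiflow has finitely many physical measures, whose basins cover almost every point. They also put forward the existence of physical measures for impulsive systems as a subject in its own right.

The impulse in \cite{AB24} is a $C^2$ map which is $C^1$ close to the inclusion. This ensures that the return map keeps the invariant cones and the simple singularity set of the Lorenz map, so that the theory of Pesin and Sataev applies. A large impulse can destroy the cones and create tangencies. A discontinuous impulse can cut unstable curves in arbitrary places and directions.

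We show that for analytic systems in dimension three with an injective return map, neither phenomenon is an obstruction. A positive Lyapunov exponent is enough to produce physical measures, and a lower bound on the exponent makes their number finite. The general statement is Theorem~\ref{th.main}. Theorems~\ref{th.lorenz} and~\ref{th.maps} specialise it to the Lorenz equations and to maps of the plane.

\subsection{Physical measures and $u$-Gibbs measures}

Let $Y$ be a semiflow on $\R^3$ and let $m$ be Lebesgue measure. The \emph{basin} $\cB_\mu$ of a compactly supported probability measure $\mu$ is the set of points $x$ such that
$$
\lim_{T\to\infty}\frac1T\int_0^T\phi(Y_t(x))\,dt=\int\phi\,d\mu
$$
for every bounded continuous $\phi$. The measure is \emph{physical} if $m(\cB_\mu)>0$. Distinct measures have disjoint basins, so there are at most countably many physical measures. The \emph{upper Lyapunov exponent} of $x$ is
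$$
\lambda(x)=\limsup_{t\to\infty}\frac1t\log\|D_xY_t\|,
$$
where, for an impulsive semiflow, $t$ avoids the impulsive times of $x$. An ergodic measure is \emph{hyperbolic} if it has one positive and one negative exponent, besides the zero exponent of the flow direction. It is a \emph{$u$-Gibbs} (or \emph{SRB}) measure if its conditional measures on local weak unstable manifolds are absolutely continuous. Equivalently, it is an integral of measures each of which is absolutely continuous on such a manifold. The definitions for maps are analogous.

Viana \cite{V98} conjectured that a smooth map with nonzero exponents Lebesgue almost everywhere has an SRB measure. Burguet \cite{B24} proved that, for a $C^\infty$ surface diffeomorphism, almost every point with a positive upper exponent is in the basin of one. See \cite{BCS23} for another proof of existence, \cite{BCS22} for finiteness results on surfaces, and \cite{BB25} for diffeomorphisms in higher dimension.

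For hyperbolic systems with discontinuities and no given smooth invariant measure, the general existence theorems known to us assume uniform hyperbolicity, together with some control of the singularities:
\begin{itemize}
\item bounds on the measure of the points whose iterates come near the singularity set \cite{P92,S92};
\item transversality of the singularities to the cones, and expansion that dominates the cutting \cite{Y85,Y98,C99,DL08,BG10};
\item an invariant stable foliation compatible with the singularities \cite{APPV09}.
\end{itemize}
The nonuniform theory of Katok and Strelcyn \cite{KS86} starts from an invariant measure which is already known to give little mass to neighbourhoods of the singularities. For piecewise \emph{expanding} maps of the plane, Buzzi \cite{Bz00} and Tsujii \cite{Ts00} discovered that analyticity can replace assumptions on the cutting.

\subsection{Analytic impulsive semiflows}

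We call $(X,\Sigma,\varphi)$ an \emph{analytic impulsive system} if the following conditions hold.
\begin{enumerate}
\item[(A1)] $X$ is a complete real-analytic vector field on $\R^3$, with flow $X_t$, and $DX$ is invertible at each equilibrium.
\item[(A2)] $S$ and $S'$ are disjoint embedded analytic surfaces transverse to $X$. The \emph{impulsive region} $\Sigma$ is the closure of a finite union of disjoint \emph{pieces} $\Sigma_a$, which are open, relatively compact, semianalytic subsets of $S$.
\item[(A3)] On $\Sigma_a$, the \emph{impulsive map} $\varphi$ agrees with an analytic diffeomorphism $\varphi_a$ from a neighbourhood of $\overline{\Sigma_a}$ in $S$ to an open subset of $S'$. The sets $\Sigma'_a=\varphi_a(\Sigma_a)$ are disjoint. We write $\Sigma'$ for the closure of their union.
\item[(A4)] No orbit of $X$ goes from $\Sigma'$ back to $\Sigma'$ without meeting $\Sigma$.
\end{enumerate}
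Recall that a set is semianalytic if it is described, near each point, by finitely many analytic equations and inequalities; see \cite{BM88}. The \emph{singularity set} is
$$
\Gamma=\bigcup_a\partial\Sigma_a\cup\partial\Sigma'_a,
$$
with boundaries taken in $S$ and $S'$. A trajectory of the \emph{impulsive semiflow} $Y$ follows $X$ until it reaches a point $z\in\Sigma$, jumps to $\varphi(z)$, and continues in the same way. The trajectories that meet $\Gamma$ form a null set, so the values of $\varphi$ on $\Gamma$ do not matter. Conditions (A3) and (A4) make the return map to $\Sigma$ injective away from the singularities.

\begin{maintheorem}\label{th.main}
Let $Y$ be the semiflow of an analytic impulsive system, let $M\subset\R^3$ be compact and let $\chi>0$. There is a finite family of ergodic hyperbolic $u$-Gibbs measures, all of them physical, whose basins contain Lebesgue almost every point of
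$$
\{x:\ Y_t(x)\in M\text{ for all }t\ge0,\ \ \lambda(x)>\chi\}.
$$
In particular, almost every point with a bounded trajectory and a positive upper Lyapunov exponent is in the basin of such a measure.
\end{maintheorem}

\subsection{Lorenz flows and maps of the plane}

A map $\psi$ defined on a region $\Sigma$ as in (A2) is \emph{injective piecewise analytic} if its restrictions to the pieces have disjoint images and extend to analytic diffeomorphisms on neighbourhoods of the closed pieces.

\begin{maintheorem}\label{th.lorenz}
Let $X$ be the vector field \eqref{eq.lorenz}, with $\sigma,b,r>0$ and $r\ne1$. Let $\Sigma$ be as in (A2), let $\psi:\Sigma\to\Sigma$ be any injective piecewise analytic map, and let $\varphi=X_{t_0}\circ\psi$ with $t_0>0$ small.
\begin{enumerate}
\item For every $\chi>0$, the basins of finitely many hyperbolic $u$-Gibbs measures cover almost all of $\{x\in\R^3:\lambda(x)>\chi\}$.
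\item Suppose that the return map $F$ and the return time $R$ of $X$ are defined almost everywhere on $\Sigma$. Suppose also that $D(F\circ\psi)$ preserves a cone field and expands its vectors by at least $e^{cR\circ\psi}$, for some $c>0$. Then the basins of finitely many physical measures contain almost every point whose trajectory meets $\Sigma$.
\end{enumerate}
\end{maintheorem}

In the second item the discontinuities of $\psi$ may be as numerous as we like, and they may be tangent to the cones. The impulses of \cite{AB24} also satisfy (A2)--(A4) when they are analytic, since their images are graphs in a short flow box issuing from $\Sigma$.

\begin{maintheorem}\label{th.maps}
Let $\Sigma\subset\R^2$ and let $f:\Sigma\to\R^2$ be injective piecewise analytic. For every $\chi>0$ there are finitely many ergodic hyperbolic $u$-Gibbs measures of $f$, all of them physical, whose basins contain almost every point $z$ whose orbit stays in $\Sigma$ and satisfies $\limsup\frac1n\log\|D_zf^n\|>\chi$.
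\end{maintheorem}

This covers the bounded orbits of the Lozi map $(x,y)\mapsto(1-a|x|+y,bx)$ for every $a$ and every $b\neq0$; compare \cite{CL84,Y85}.

\begin{remark}
Injectivity and the dimension both matter. The following example is of the kind studied in \cite{KR06}. On the triangle $0\le y\le x\le1$, put
$$
f(x,y)=\Big(\frac x2,\frac{3y-jx}2\Big)\qquad\text{when } j<3y/x<j+1,\quad j=0,1,2.
$$
Vertical vectors are multiplied by $3/2$, but all orbits converge to the origin, and there is no $u$-Gibbs measure. Adding a coordinate $z\mapsto(z+j)/4$ on $[0,1]$ gives an injective example in dimension three, hence a semiflow in dimension four.

We do not treat impulses of finite smoothness or impulsive regions tangent to the flow. Nor do we address the uniqueness or stability of the measures.
\end{remark}

Our proof follows the plan of Burguet \cite{B24}, which builds on the work of Yomdin \cite{Yo87}. One subdivides an expanding curve into a tree of pieces of bounded geometry, finds many times at which the piece containing a typical point is large, and ends with a density argument. Equilibria are handled by Liao's rescaling; see \cite{GY18}.

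The main new difficulty is that a large piece may have been shredded by the discontinuities, particularly if it once ran almost along one of them. Injectivity lets us bound the number of branches arriving at a point (Proposition~\ref{pr.complexity}). It follows that an expanding curve can rarely come extremely close to $\Gamma$ (Lemma~\ref{le.avoid}). Jensen's formula turns this into a bound on the number of cuts, and we obtain large uncut pieces with positive frequency (Proposition~\ref{pr.good}). The same estimate gives the slow recurrence needed for Pesin theory in Section~\ref{se.physical}.

\section{Paths, holonomies and complexity}

Fix the system, $M$ and $\chi$. We may assume that $M\supset\Sigma\cup\Sigma'$, and we write $M_1$ for the closed unit neighbourhood of $M$. Shrink $S$ and $S'$ to small neighbourhoods of $\Sigma$ and $\Sigma'$. By transversality, there is a small $c_0>0$ such that trajectories stay only a bounded time at a stretch within $3c_0$ of $\Sigma\cup\Sigma'$. Multiplying $X$ by a small constant only rescales time and $\chi$. We may therefore assume that:
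\begin{itemize}
\item the meetings of an orbit of $X$ with $S\cup S'$ are at least $10$ time units apart;
\item $|X|\le c_0/10$ and $\|DX\|\le10^{-3}$ on a complex neighbourhood of $M_1$.
\end{itemize}
A point is \emph{free} if its distance to $\Sigma\cup\Sigma'$ is at least $c_0$. There is $\tau_0$ such that, in every time interval of length $\tau_0$, a trajectory in $M_1$ is more than $5c_0/2$ away from $\Sigma\cup\Sigma'$ at some integer time.

Near each point of $\Gamma$ there is a nonzero analytic function $g$ on $S\cup S'$ which vanishes on $\Gamma$ and is bounded by $1$ on a complex neighbourhood. Choose finitely many of these functions, on closed discs whose concentric halves cover a neighbourhood of $\Gamma$. Let $\hG\supset\Gamma$ be the union of their zero sets. This is a compact semianalytic curve, so it can be covered by $C/\rho$ balls of radius $\rho$, for any $\rho\le 1$. By \L ojasiewicz's inequality there is $q\ge1$ such that, on each of the half discs,
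\begin{equation}\label{eq.loj}
|g|\ge C^{-1}\dist(\cdot,\hG)^q .
\end{equation}

\subsection{Paths and branches}

A \emph{path} is a right-continuous curve $\omega$ which solves $\dot\omega=X(\omega)$ except at a discrete set of jumps. Each jump has a label $a$ and goes from a point $z\in\overline{\Sigma_a}$ to $\varphi_a(z)$. A path is not obliged to jump when it meets $\Sigma$. It is \emph{regular} if it avoids $\Gamma$, left limits included, and meets $\Sigma\cup\Sigma'$ only at its jumps.

Regular paths are trajectories of $Y$. Reversing time turns them into the regular paths of $(-X,\Sigma',\varphi^{-1})$. In particular, a regular path is determined, in both time directions, by any one of its points.

Extend $\varphi_a$ to a neighbourhood of $\overline{\Sigma_a}$ in $\R^3$ by $X_s(z)\mapsto X_s(\varphi_a(z))$. Given a path with $\omega(0)=x$, compose these extensions with the flow maps between the jumps in $(0,t]$. This gives a local analytic diffeomorphism $\Phi^t_x$, the \emph{branch} of the path, which preserves $X$ and sends $x$ to $\omega(t)$.

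For $X(x)\ne0$, put $\cN_x=X(x)^\perp$ and $e_x(v)=x+|X(x)|v$. Let $\pi_x$ be the projection along short orbit segments to the plane $e_x(\cN_x)$, followed by $e_x^{-1}$. The \emph{holonomy} of the path is
$$
H^t_x=\pi_{\omega(t)}\circ\Phi^t_x\circ e_x:(\cN_x,0)\longrightarrow(\cN_{\omega(t)},0).
$$
We write $DH_x^t$ for its derivative at $0$.

The rescaled field $v\mapsto X(x+|X(x)|v)/|X(x)|$ is holomorphic on a ball of fixed radius, has norm one at the origin and has small derivative. Hence $\pi_x$ and the holonomies of duration at most one have uniform bounds in rescaled coordinates, however close $x$ is to an equilibrium. Consequently there is $\Lambda\ge1$ such that, for all paths in $M_1$,
\begin{equation}\label{eq.Lambda}
\begin{minipage}{0.84\textwidth}
$\Phi^t_x$, $H^t_x$ and their inverses are holomorphic on balls of radius $e^{-\Lambda(t+1)}$, with first and second derivatives bounded by $e^{\Lambda(t+1)}$.
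\end{minipage}
\end{equation}
Decreasing $\chi$, we assume $\chi\le1$.

In rescaled coordinates $D\Phi^1_x$ is a bounded block triangular matrix, with diagonal blocks $1$ and $DH^1_x$. Therefore
\begin{equation}\label{eq.shear}
\|D\Phi^n_x\|\le \frac{C}{|X(x)|}\sum_{k=0}^n\|DH^k_x\| .
\end{equation}

Two paths have \emph{the same itinerary} on $[0,t]$ if they have the same sequence of labels and corresponding jump times differ by less than $1$. Suppose that, in addition, their initial points or their final points are within $e^{-\Lambda(t+1)}$. Enlarging $\Lambda$ if necessary, their branches are then the same analytic map. Indeed, crossings of $S\cup S'$ are $10$ units apart, so each jump of one path is the continuation of the corresponding jump of the other.

Let $\omega$ be regular, with $x=\omega(0)$ free. Let $v_k$ be the successive images of $v_0\in\cN_x$ under the holonomies of duration one, for $k$ in an interval of $\Z$ containing $0$. There is $c_1>0$ with the following property. If
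\begin{equation}\label{eq.follow}
|v_k|\le c_1\min\{1,\dist(\omega([k-1,k+1]),\Gamma)\}
\end{equation}
for all these $k$, then applying the jumps of $\omega$ to $e_x(v_0)$ gives a regular path. This is because corresponding crossing points lie in the same piece, or both lie outside $\Sigma\cup\Sigma'$. We say that this path \emph{follows} $\omega$. The time lag between the two is at most $C\sum|v_k|$. If the $|v_k|$ are summable over $k\ge0$, the two paths have the same forward time averages, and likewise for $k\le0$ and backward averages.

\begin{lemma}\label{le.apriori}
Preimages of null sets by $Y_t$ are null, and almost every trajectory is eventually regular. For almost every $x$ whose trajectory is regular and stays in $M$, there is $c(x)>0$ with
\begin{equation}\label{eq.apriori}
\dist(Y_t(x),\hG)\ge c(x)e^{-10\Lambda t}\qquad\text{for all }t\ge0.
\end{equation}
\end{lemma}

\begin{proof}
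Until a trajectory meets $\Gamma$, it is described by one of countably many local diffeomorphisms preserving $X$. So the trajectories meeting $\hG$ form a null set, and preimages of null sets are null. By (A4), a trajectory avoiding $\Gamma$ is regular after its first visit to $\Sigma'$. If there is no such visit, it is regular at all positive times.

If a path comes within $\rho$ of $\hG$ during $[n,n+1]$, then its position at time $n$ belongs to a fixed set of volume at most $C\rho$. On the points under consideration $Y_n$ is injective, with Jacobian at least $e^{-3\Lambda(n+1)}$. Take $\rho=e^{-10\Lambda n}$ and apply the Borel--Cantelli lemma.
\end{proof}

\subsection{Complexity}

We count sectors at a point, as in the planar theory \cite{Bz00,Ts00}. Here injectivity takes the place of expansion.

\begin{proposition}\label{pr.complexity}
For every $\eta>0$ there is $C$ such that the following holds for all $t\ge0$. The regular paths $[0,t]\to M$ starting in a given set of diameter at most $C^{-1}e^{-\Lambda t}$ split into at most $Ce^{\eta t}$ classes, each consisting of paths with the same itinerary. The same is true of the regular paths ending in such a set.
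\end{proposition}

\begin{proof}
We do not use (A4), so the second assertion follows from the first by reversing time. Let $G$ send $z\in\Sigma\setminus\Gamma$ to the next point of $\Sigma$ on the orbit of $\varphi(z)$, whenever this flight exists and is regular. The partial map $G$ is injective.

A \emph{sector} at $z$ is the germ at $z$ of a connected component of the complement in $S$ of a semianalytic curve germ, possibly empty. A collection of $h$ half-branches divides a sector into at most $h+1$ sectors. Let $h_0$ bound the number of half-branches of $\Gamma$ at any point.

Fix $z\in\Sigma$. We define generations of disjoint sectors at $z$. Generation $0$ consists of the components of the germ of $\Sigma\setminus\Gamma$. Let $U$ belong to generation $k$. Inductively, $G^k|_U$ extends to an analytic diffeomorphism near $z$, which maps $U$ onto a sector $U'\subset\Sigma_a$ at a point $z'$, and the total duration of the $k$ flights has a limit $\tau(U)$ at $z$.

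Let $t_1<t_2<\cdots$ be the positive times at which the $X$-orbit of $\varphi_a(z')$ meets $\Sigma\cup\Sigma'$. Then $t_j\ge j$. Pull $\Gamma$ back to $z'$ from the first $j$ meeting points. This divides $U'$ into at most $h_0j+1$ sectors. In each of them, either all points have a regular flight ending near the $j$th meeting point, in one piece, or none has. The preimages in $U$ of the sectors of the first kind are children of $U$, with $\tau=\tau(U)+t_j$. We do this for every $j$.

Give $U$ the weight $e^{-\eta\tau(U)}$, and let $a_k$ be the total weight of generation $k$. We claim that $a_k$ is bounded, uniformly in $k$ and $z$.

Put $w=1+\sum_j(h_0j+1)e^{-\eta j/2}$. The children of a sector weigh at most $w$ times as much as the sector. Those with $t_j>R$ weigh at most $we^{-\eta R/2}$ times as much. Choose $p$ with $3e^{-\eta p}\le1/4$, and then $R$ with $pw^pe^{-\eta R/2}\le1/4$. The sectors of generation $k+p$ for which one of the last $p$ flights is longer than $R$ then weigh at most $a_k/4$ in total. Call the others \emph{short}.

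Let $\Gamma^*$ be the set of $z_0\in\Sigma$ admitting a chain
$$
z_{l+1}=X_{s_l}(\varphi_{a_l}(z_l)),\qquad z_l\in\overline{\Sigma_{a_l}},\quad 0\le s_l\le R+1\qquad(0\le l<i),
$$
with $0\le i\le p$ and $z_i\in\Gamma$. This set is compact and subanalytic, and it has dimension at most one by transversality. So it is a finite union of points and arcs \cite{BM88}. Outside a finite set $V$, it has at most two half-branches at each point. Let $h_1$ be the total number of its half-branches at points of $V$.

Let $U$ be in generation $k$. The images under $G^k$ of its short descendants are disjoint sectors in $U'$, whose boundaries in $U'$ lie in $\Gamma^*$. Their number is thus at most one plus the number of half-branches of $\Gamma^*$ at $z'$ contained in $U'$. This is at most $3$ when $z'\notin V$. Since $G^k$ is injective, each half-branch at a point of $V$ is contained in at most one of the sectors $U'$ based at that point. So the short sectors weigh at most $3e^{-\eta p}a_k+h_1$, and
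$$
a_{k+p}\le \tfrac12a_k+h_1 .
$$
As $a_k\le(h_0+1)w^k$, the claim follows.

Now let $x\in M$ and $t\ge1$. The $X$-orbit of $x$ meets $\Sigma$ at most $t+1$ times during $[0,t]$. Consider a regular path of duration at most $t$ which starts close enough to $x$ and has $k+1$ jumps. Its first jump takes place near one of those meeting points, in a sector of generation $k$ with $\tau\le t+1$. That sector determines the itinerary. So there are at most $Ct^2e^{\eta t}$ classes near $x$, with $C$ independent of $x$ and $t$.

Fix $t_*$ for which this bound is at most $e^{2\eta t_*}$, and let $d_*$ be a Lebesgue number of the resulting cover of $M$. By \eqref{eq.Lambda}, paths with the same itinerary which start within $C^{-1}e^{-\Lambda t}$ of each other remain within $d_*$ up to time $t$, if $C$ is large. We may therefore apply the bound on successive intervals of length $t_*$, obtaining at most $e^{2\eta(t+t_*)}$ classes. Since $\eta$ is arbitrary, the proof is complete.
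\end{proof}

\section{Growth of curves}

Set
$$
\theta=\frac\chi8,\qquad \beta=\frac{\chi}{320\Lambda},\qquad \alpha=\frac{\theta}{20\Lambda},\qquad c=\frac{\alpha\theta}{40},\qquad \eta=\frac{c\alpha\beta}{100}.
$$
We then choose, in this order, a large integer $N$, a small $\delta$, the number $\delta_1=\delta e^{-4\Lambda N}$, a large integer $T_1$, the integer $T_2=\lceil T_1/\beta\rceil$, a small $\delta_2$, and a large integer $T$. All of them depend only on the system, $M$ and $\chi$.

\subsection{Standard curves}

Let $\D=\{z\in\C:|z|<4\}$. A \emph{standard curve} is a holomorphic map $\gamma:\D\to\C^3$, real on the real axis, such that:
\begin{itemize}
\item $\gamma([-1,1])$ meets $M$ and consists of free points;
\item $X(\gamma(0))\neq0$, and its line makes an angle of at least $\pi/4$ with $\gamma'(0)$;
\item we have
\begin{equation}\label{eq.standard}
\sup_\D|\gamma'-\gamma'(0)|\le\frac{|\gamma'(0)|}{10}\qquad\text{and}\qquad 0<L(\gamma):=\frac{|\gamma'(0)|}{|X(\gamma(0))|}\le\delta .
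\end{equation}
\end{itemize}
The curve is \emph{long} if $L(\gamma)\ge\delta_1$. It is \emph{large} if it is long and $|X(\gamma(0))|\ge\delta_2$. The set $\cC$ of large curves is compact for locally uniform convergence. We write $\mathcal J^t_\gamma(u)$ for the factor by which $DH^t_{\gamma(u)}$ stretches the component of $\gamma'(u)$ in $\cN_{\gamma(u)}$.

\begin{lemma}\label{le.jensen}
Let $w$ be holomorphic on $\D$, with $0<\sup|w|\le e^K|w(u_0)|$ for some $u_0\in[-1,1]$ and $K\ge1$. Then, for an absolute constant $C$:
\begin{enumerate}
\item $w$ has at most $CK$ zeros in $\{|z|\le3\}$;
\item for each $R\ge1$, all $u\in[-1,1]$ outside a set of length $CK^2/R$ satisfy $|w'/w|\le R$ on $\{|z-u|\le1/R\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from Jensen's formula. Let $z_i$ be these zeros. The Borel--Carath\'eodory inequality, applied to the logarithm of $w/\prod(z-z_i)$, gives
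$$
\Big|\frac{w'(z)}{w(z)}-\sum_i\frac1{z-z_i}\Big|\le CK\qquad\text{for }|z|\le2.
$$
Remove the points within $C'K/R$ of a zero, with $C'$ large. This proves the second item when $R\ge2CK$. For smaller $R$ the assertion is vacuous, after enlarging the constant.
\end{proof}

For $\gamma\in\cC$ and $t\ge0$, let $Q(\gamma,t)$ be the set of $u\in[-1,1]$ such that the trajectory of $\gamma(u)$ is regular, stays in $M$, comes within $e^{-10\Lambda t}$ of $\hG$ during $[t,t+1]$, and satisfies $\mathcal J_\gamma^t(u)\ge e^{\theta t/8}$. The next estimate requires no transversality.

\begin{lemma}\label{le.avoid}
For large $t$ and all $\gamma\in\cC$, the set $Q(\gamma,t)$ is covered by $Ce^{(10\Lambda+\eta)t}$ intervals of length $Ce^{-(10\Lambda+\theta/8)t}$.
\end{lemma}

\begin{proof}
Put $\rho=e^{-10\Lambda t}$, and cover the closed $\rho$-neighbourhood of $\hG$ by $C/\rho$ open balls of radius $3\rho$. For $u\in Q(\gamma,t)$, choose a time $s\in[t,t+1]$, not a jump time, at which $Y_s(\gamma(u))$ is in one of the balls. Sort the points $u$ by the ball and by the itinerary on $[s-t,s]$. The second assertion of Proposition~\ref{pr.complexity} gives at most $Ce^{\eta t}/\rho$ classes.

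Let $u,u'$ be in the same class, with times $s,s'$, and put $x=\gamma(u)$ and $x'=\gamma(u')$. These points are free, so they do not jump during $[0,1]$. By \eqref{eq.Lambda}, the points $X_{s-t}(x)$ and $X_{s'-t}(x')$ are within $Ce^{\Lambda t}\rho$ of each other. Since $\gamma$ is large and transverse to $X$, we get $|u-u'|\le Ce^{\Lambda t}\rho$.

On the other hand, $H^s_x(\pi_x(x'))=\pi_{Y_s(x)}(Y_{s'}(x'))$ has norm at most $C\rho$, because $|X|$ is bounded below near $\hG$. Taylor's formula gives
$$
C\rho\ \ge\ C^{-1}e^{\theta t/8}|u-u'|-Ce^{\Lambda t}|u-u'|^2 .
$$
By the first bound on $|u-u'|$, the quadratic term is negligible for large $t$. Hence $|u-u'|\le C\rho e^{-\theta t/8}$.
\end{proof}

\subsection{The tree}\label{se.tree}

Fix a standard curve $\gamma_0$. We build a tree whose nodes are triples $v=(I,\gamma,A)$. Here $I$ is a dyadic subinterval of $[-1,1]$, the curve $\gamma$ is standard, and $A\subset I$ is a Borel set. We identify $I$ with $[-1,1]$ by the increasing affine map, and call the image $u$ of $\xi\in I$ its \emph{position} in $v$.

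For $\xi\in A$, the trajectory of $\gamma_0(\xi)$ will be regular up to a time at which it is at $\gamma(u)$. For $\xi\in I\setminus A$, the point $\gamma(u)$ is obtained by analytic continuation and need not lie on that trajectory. The root is $([-1,1],\gamma_0,[-1,1])$.

We describe the children of $(I,\gamma,A)$. Let $p\in\gamma([-1,1])$ have a trajectory which is regular and in $M$ during $[0,2N]$. Let $s$ be the first integer, at least $N$, for which $\Phi^s_p(\gamma(0))$ is at least $2c_0$ away from $\Sigma\cup\Sigma'$. Then $s\le2N$. The \emph{class} of $p$ is the set of $u$ such that the trajectory of $\gamma(u)$ is regular on $[0,s]$ and has there the same itinerary as $p$.

The rule defining $s$ depends only on the branches, so two classes are equal or disjoint. By Proposition~\ref{pr.complexity}, applied with $\eta/4$, there are at most $e^{\eta N}$ classes if $N$ is large and $\delta$ is small. For each class choose such a point $p$, and put
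$$
\tilde\gamma=e_{Y_s(p)}\circ H^s_p\circ\pi_p\circ\gamma .
$$
For small $\delta$, this curve is holomorphic on $\D$, lies in a plane, and is almost normal to $X$. If $u$ is in the class, then the trajectory of $\gamma(u)$ reaches $\tilde\gamma(u)$ after a time in $[s-1,s+1]$.

Partition $I$ into the maximal dyadic intervals $I'$ such that $|I'|\le e^{-\theta N}|I|$ and the curve $\tilde\gamma$, reparametrised by the position in $I'$, satisfies \eqref{eq.standard}. Each $I'$ whose curve meets $M$ gives a child. Its set $A'$ consists of the points of $A\cap I'$ whose position in $I$ belongs to the class.

By \eqref{eq.Lambda}, we have $\sup_\D|\tilde\gamma'|\le Ce^{6\Lambda N}\inf_{[-1,1]}|\tilde\gamma'|$. Cauchy's estimate then shows that all intervals of relative length at most $e^{-7\Lambda N}$ satisfy the requirements. So
\begin{equation}\label{eq.ratio}
e^{-8\Lambda N}\le|I'|/|I|\le e^{-\theta N}.
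\end{equation}
A point of $I$ belongs to the intervals of at most $e^{\eta Nj}$ descendants $j$ levels below $v$.

Suppose that the trajectory of $x=\gamma_0(\xi)$ is regular and stays in $M$. Then $\xi$ determines an infinite sequence of nodes $(I_k,\gamma_k,A_k)$ with $\xi\in A_k$. It also determines positions $u_k$ and times $t_k$ with
$$
Y_{t_k}(x)=\gamma_k(u_k)\qquad\text{and}\qquad N-1\le t_{k+1}-t_k\le 2N+1.
$$
For $i\le k$ we have, up to an absolute multiplicative constant,
\begin{equation}\label{eq.stretch}
\mathcal J^{t_k-t_i}_{\gamma_i}(u_i)\asymp\frac{L(\gamma_k)}{L(\gamma_i)}\,\frac{|I_i|}{|I_k|}.
\end{equation}
Moreover, for $0\le t\le t_k$, the germ $(H^t_{Y_{t_k-t}(x)})^{-1}\circ\pi_{\gamma_k(u_k)}\circ\gamma_k$ at $u_k$ extends holomorphically to $\D$, and
\begin{equation}\label{eq.back}
\sup_\D\big|(H^t_{Y_{t_k-t}(x)})^{-1}\circ\pi_{\gamma_k(u_k)}\circ\gamma_k\big|\le\sqrt\delta\,e^{-\theta t/3}.
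\end{equation}
Indeed, if $t_k-t\in[t_i,t_{i+1}]$, this map is the image of the part of $\gamma_i$ corresponding to $I_k$ under a holonomy of duration at most $2N+1$. It is therefore bounded by $Ce^{3\Lambda N}\delta e^{-\theta N(k-i)}$.

It remains to describe where a class can end. Apply the jumps of $p$ to all points of $\gamma$, using the extended maps $\varphi_a$. The resulting curves stay close together during $[0,s]$. Near $\Sigma\cup\Sigma'$, they meet $S\cup S'$ at corresponding points $z_1(u),\dots,z_l(u)$, where $l\le N$ and each $z_i$ is holomorphic on $\D$. If $z_i([-1,1])$ meets $\Gamma$, it lies in one of the half discs in \eqref{eq.loj}. We then call $g\circ z_i$ a \emph{cut function} of the class. It is holomorphic and bounded by $1$ on $\D$.

A point $z_i(u)$ can enter or leave one of the sets $\Sigma_a$, $\Sigma_a'$ only through $\Gamma$. Therefore
\begin{equation}\label{eq.cuts}
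\begin{minipage}{0.84\textwidth}
a subinterval of $[-1,1]$ which meets a class and contains no zero of its cut functions is contained in that class.
\end{minipage}
\end{equation}

\subsection{Rare descendants}

Let $v=(I,\gamma,A)$ be a node and let $j\ge1$. A descendant $(I',\gamma^*,A')$, situated $j$ levels below $v$, is \emph{rare for $v$} in each of the following cases.
\begin{enumerate}
\item[(R1)] $j=1$, the curve $\gamma$ is not long, and $|I'|<e^{-2\theta N}|I|$.
\item[(R2)] $T_1\le j\le T_2$, the curve $\gamma^*$ is long, and $|X(\gamma(0))|<\delta_2$.
\item[(R3)] $j\ge T$, the curve $\gamma$ is large, and $I'$ contains a point whose position in $v$ is in $Q(\gamma,t)$, for some integer $t\in(\alpha N(j-1),\alpha Nj]$.
\item[(R4)] $j\ge T$, and $I'$ contains a point whose position in $v$ is a zero of a cut function of $v$ having at most $j^2$ zeros in $[-1,1]$.
\end{enumerate}

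\begin{lemma}\label{le.weight}
For every $v$ and $j$, the sum of $|I'|/|I|$ over the rare descendants $j$ levels below $v$ is at most $e^{-cNj}$.
\end{lemma}

\begin{proof}
We show that each case contributes at most $\frac14e^{-cNj}$.

\emph{Case (R1).} Fix a class. Write $\tilde\gamma'=(w_1,w_2)$ in real orthonormal coordinates of its plane, and put $w=w_1+iw_2$. On the real axis $|w|=|\tilde\gamma'|$, and $w_1-iw_2$ is the reflection $\overline{w(\bar z)}$. So the first condition in \eqref{eq.standard} holds on any disc with real centre on which $\log w$ varies by at most $1/50$. The second condition holds on all subintervals, since $\gamma$ is not long.

Apply Lemma~\ref{le.jensen} to $w$, with $K=7\Lambda N$ and $R=e^{2\theta N}/1000$. By maximality, the dyadic parent of a rare interval $I'$ fails the first condition. It must therefore lie in the exceptional set of that lemma. The contribution is at most $Ce^{\eta N}(\Lambda N)^2e^{-2\theta N}$, which suffices for large $N$.

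\emph{Case (R2).} If $\delta_2$ is small, then $X_t(\gamma(\D))$ stays very near one equilibrium for $0\le t\le3NT_2$. There is at most one class at each of these levels, with $s=N$. So the descendants have disjoint intervals, and their curves differ from $X_{Nj}\circ\gamma$ by a flow time of at most $j$.

Put $V=X\circ X_{Nj}\circ\gamma$. On the interval of a long descendant, \eqref{eq.Lambda}, \eqref{eq.ratio} and the invertibility of $DX$ give
$$
\frac{|V'|}{|V|}\ge C^{-1}\frac{|(X_{Nj}\circ\gamma)'|}{|V|}\ge C^{-1}\delta_1e^{(\theta N-\Lambda)j}.
$$
Let $V_*=\min_{[-1,1]}|V|$. Since $V=DX_{Nj}\cdot X(\gamma)$, we have $\sup_\D|V|\le e^{3\Lambda Nj}V_*$. Apply Lemma~\ref{le.jensen} to the three functions $V_l+iV_*$, where $V_l$ are the coordinates of $V$. On $[-1,1]$ their moduli lie between $V_*$ and $2|V|$. The contribution is thus at most $C(\Lambda Nj)^2\delta_1^{-1}e^{-(\theta N-\Lambda)j}$. Here $C$ does not depend on $T_1$, $T_2$ or $\delta_2$, so this suffices for large $T_1$.

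\emph{Case (R3).} We have $e^{-\theta Nj}\le e^{-(10\Lambda+\theta/8)t}$ and $t\ge\alpha Nj/2$. So the descendants are no longer than the intervals in Lemma~\ref{le.avoid}. They overlap at most $e^{\eta Nj}$ times, and there are at most $N$ values of $t$. The contribution is at most
$$
CN\exp\big((2\eta-\alpha\theta/16)Nj\big).
$$
Since $\alpha\theta/16=5c/2$, this suffices for large $T$.

\emph{Case (R4).} There are at most $Ne^{\eta N}j^2$ zeros to consider. The contribution is at most $CNe^{\eta N}j^2e^{(\eta-\theta)Nj}$, which suffices for large $T$.
\end{proof}

Given $\xi$, we call $[k,k+j]$ a \emph{rare window} if its node at level $k+j$ is rare for its node at level $k$.

\begin{lemma}\label{le.windows}
For almost every $\xi$ and all large $n$, the rare windows contained in $[0,n]$ cover at most $\alpha\beta n/5$ integers.
\end{lemma}

\begin{proof}
Suppose that they cover more. Any finite family of intervals has a disjoint subfamily covering half of its union, and a window of length $j$ contains at most $2j$ integers. So there are disjoint rare windows of total length at least $\alpha\beta n/20$.

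There are at most $4^{n+1}$ families of disjoint windows in $[0,n]$. Fix one. Use Lemma~\ref{le.weight} across each of its windows, and the overlap bound $e^{\eta N}$ at every other level. The nodes of level $n$ for which all these windows are rare then have total length at most
$$
2\exp(\eta Nn-c\alpha\beta Nn/20)=2e^{-4\eta Nn}.
$$
For large $N$, the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Large uncut curves}

We call $\xi$ \emph{expanding} if the trajectory of $x=\gamma_0(\xi)$ is regular, stays in $M$, satisfies \eqref{eq.apriori}, and has $\limsup\frac1t\log\mathcal J^t_{\gamma_0}(\xi)>\chi$.

\begin{proposition}\label{pr.good}
There are $C_0\ge1$ and $\delta_3\in(0,1/2)$, independent of $\gamma_0$, with the following property. For almost every expanding $\xi$ there are infinitely many $n$ for which at least $\beta n$ integers $k\in[\beta n,n]$ are \emph{good}, in the sense that:
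\begin{enumerate}
\item[(G1)] $\gamma_k$ is large;
\item[(G2)] $\dist(Y_{t_k-t}(x),\hG)\ge e^{-C_0(t+1)}$ for $0\le t\le t_k$;
\item[(G3)] $A_k$ contains the interval $J_k=\{\xi'\in I_k:|\xi'-\xi|\le\delta_3|I_k|\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\xi$ satisfying Lemma~\ref{le.windows}. By \eqref{eq.stretch}, there are infinitely many $n$ with $|I_n|\le e^{-\chi Nn/2}|I_0|$. Fix a large one. Call an integer \emph{marked} if it belongs to a rare window contained in $[0,5n/\alpha]$. There are at most $\beta n$ marked integers.

\emph{Large curves.} By \eqref{eq.ratio}, at least $\chi n/(32\Lambda)=10\beta n$ integers $k<n$ satisfy $|I_{k+1}|<e^{-2\theta N}|I_k|$. If such a $k$ is unmarked, then $\gamma_k$ is long, by (R1).

Suppose that $k$ is unmarked and that $\gamma_k$ is long but not large. By (R2), none of the curves at the levels in $[k+T_1,k+T_2]$ is long. So any $T_2$ consecutive integers contain at most $T_1$ such values of $k$. Consequently
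$$
E=\{k\le n:\ k\text{ is unmarked and }\gamma_k\text{ is large}\}
$$
has at least $7\beta n$ elements.

Call $k\in E$ \emph{dense} if $\#(E\cap(k-j,k])\ge\beta j$ for all $1\le j\le k$. Working from right to left, we can cover the elements which are not dense by disjoint intervals in which $E$ has proportion less than $\beta$. So there are at most $\beta n$ of them. It suffices to show that every dense $k\ge\beta n$ satisfies (G2) and (G3).

\emph{Distance to the singularities.} Put $C_1=\lceil20\Lambda/\theta\rceil$ and $C_2=\lceil 2C_1/\beta\rceil$. Let $l<k$ and $d=\max\{k-l,T\}$. We claim that
\begin{equation}\label{eq.claim}
\dist(Y_s(x),\hG)\ge e^{-40\Lambda C_2Nd}\qquad\text{for }s\in[t_l,t_{l+1}].
\end{equation}
If $C_2d>k$, this follows from \eqref{eq.apriori}, because $s\le3Nk$ and $k$ is large.

Otherwise, density provides $i\in E$ with $C_1d\le k-i\le C_2d$. Let $t=\lfloor s-t_i\rfloor$, so that $NT\le t\le3N(k-i)$. Since $\gamma_k$ is long, \eqref{eq.stretch}, \eqref{eq.ratio} and \eqref{eq.Lambda} give
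$$
\mathcal J^t_{\gamma_i}(u_i)\ge C^{-1}e^{-4\Lambda N}e^{\theta N(k-i)}e^{-3\Lambda Nd}\ge e^{\theta N(k-i)/2}\ge e^{\theta t/8}.
$$
The integer $j=\lceil t/(\alpha N)\rceil$ satisfies $j\ge T$ and $i+j\le5n/\alpha$. As $\gamma_i$ is large and $i$ is unmarked, (R3) shows that $u_i\notin Q(\gamma_i,t)$. Hence $\dist(Y_s(x),\hG)\ge e^{-10\Lambda t}$. This proves \eqref{eq.claim}, and (G2) follows.

\emph{Absence of cuts.} Let $l<k$, and let $w$ be a cut function of the class of $\xi$ at level $l$. By \eqref{eq.claim} and \eqref{eq.loj}, we have $|w(u_l)|\ge e^{-C_3Nd}$, where $C_3$ does not depend on $T$.

If $k-l\ge T$, then Lemma~\ref{le.jensen} shows that $w$ has at most $CC_3N(k-l)\le(k-l)^2$ zeros in $[-1,1]$, provided that $T$ is large. Since $k$ is unmarked, (R4) shows that none of them corresponds to a point of $I_k$.

If $k-l<T$, then $|w(u_l)|\ge e^{-C_3NT}$, while $|w'|\le1$ on $[-1,1]$. So no zero of $w$ corresponds to a point of $J_k$, for $\delta_3=\frac14e^{-C_3NT}$.

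Applying \eqref{eq.cuts} at the levels $0,\dots,k-1$ gives $J_k\subset A_k$.
\end{proof}

We also need the distribution of the positions $u_k$. Call a node $(I,\gamma,A)$ \emph{fat} if $\gamma$ is large and $|A|\ge\delta_3|I|$. The nodes at good times are fat.

\begin{lemma}\label{le.lln}
Let $\Psi\ge0$ be continuous on $\cC$, and let $\phi\ge0$ be Lipschitz on $[-1,1]$. For almost every $\xi$,
$$
\limsup_{n\to\infty}\frac1n\sum_{\substack{k\le n\\ \text{node $k$ is fat}}}\Psi(\gamma_k)\Big(\phi(u_k)-\delta_3^{-1}\int_{-1}^1\phi\Big)\le0 .
$$
\end{lemma}

\begin{proof}
Take $\xi$ uniformly distributed in $[-1,1]$. On the set $A$ of a fat node of level $k$, let $Z_k$ be $\Psi(\gamma_k)$ times the difference between $\phi(u_k)$ and its mean over $A$. Put $Z_k=0$ elsewhere. That mean is at most $\delta_3^{-1}\int\phi$, so it is enough to show that $\frac1n\sum_{k\le n}Z_k\to0$ almost surely.

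Let $l>k$. On the set $A$ of a node of level $l$, the function $Z_l$ has mean zero and $Z_k$ oscillates by at most $Ce^{-\theta N(l-k)}$. Hence $|\mathbb E(Z_kZ_l)|\le Ce^{-\theta N(l-k)}$, and $\sum_{k\le n}Z_k$ has second moment $O(n)$. This gives almost sure convergence along the squares. As the $Z_k$ are bounded, it holds along all integers.
\end{proof}

\section{Physical measures}\label{se.physical}

Let $\mu^1,\mu^2,\dots$ be the list of all ergodic hyperbolic $u$-Gibbs measures of $Y$ which are physical. It may be finite or empty. Let $\cB_i$ be the union of the basins of its first $i$ members, or of all of them if there are fewer. Throughout this section we assume that Theorem~\ref{th.main} fails for $M$ and $\chi$, and we derive a contradiction.

\subsection{A limit measure}

For each $i$, there is a set of positive volume outside $\cB_i$ whose points have trajectories in $M$ and satisfy $\lambda>\chi$. Moving it forward by an integer time and using Lemma~\ref{le.apriori}, we may assume that these trajectories are regular, satisfy \eqref{eq.apriori}, and start more than $2c_0$ away from $\Sigma\cup\Sigma'$.

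By \eqref{eq.shear}, the upper exponent of $DH^t_x$ exceeds $\chi$ on this set. In a small ball, choose two independent constant directions almost normal to $X$. At each point, one of them realises that exponent. By Fubini's theorem, there is a standard straight segment $\gamma_0^{(i)}$ with a set of positive length of expanding parameters whose points are outside $\cB_i$.

Choose a density point $\xi_i$ of this set which satisfies Proposition~\ref{pr.good}, and also Lemma~\ref{le.lln} for a countable dense family of pairs $(\Psi,\phi)$. Then choose $n_i\ge i$ as in Proposition~\ref{pr.good}, so large that the averages in Lemma~\ref{le.lln} are at most $1/i$ for the first $i$ pairs, and that
\begin{equation}\label{eq.density}
\big|\{\xi\in J_k:\gamma_0^{(i)}(\xi)\in\cB_i\}\big|\le|J_k|/i\qquad\text{for all good }k\in[\beta n_i,n_i].
\end{equation}

Let $\cT$ be the space of paths defined on $\R$ which lie in $M$ for $t\ge0$. Convergence in $\cT$ means local convergence of the jump times and labels, and convergence of the positions at all times at which the limit does not jump. This space is compact and metrisable, and the time shifts $\vartheta_t$, $t\ge0$, act continuously on it. Extend the trajectory of $\gamma^{(i)}_0(\xi_i)$ to negative times by the flow of $X$, obtaining $\omega_i\in\cT$. Define
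$$
\bar\mu_i=\frac1{3Nn_i}\int_0^{3Nn_i}\delta_{\vartheta_t\omega_i}\,dt,\qquad
\nu_i=\frac1{n_i}\sum_{\substack{k\in[\beta n_i,n_i]\\ k\text{ good}}}\delta_{(\gamma_k,u_k,\vartheta_{t_k}\omega_i)},\qquad
P_i=\frac1{n_i}\sum_{\substack{k\le n_i\\ \text{node $k$ fat}}}\delta_{\gamma_k}.
$$
Along a subsequence, these converge to measures $\bar\mu$ on $\cT$, $\nu$ on $\cC\times[-1,1]\times\cT$, and $P$ on $\cC$. The measure $\bar\mu$ is invariant. It is carried by the paths contained in $M$, on which $\vartheta$ is a flow. Write $\nu_\cT$ for the marginal of $\nu$ on $\cT$.

\begin{lemma}\label{le.limit}
The limit measures have the following properties.
\begin{enumerate}
\item The mass of $\nu$ is at least $\beta$, and its marginal on $\cC\times[-1,1]$ is at most $\delta_3^{-1}P\times du$.
\item $\int_0^1(\vartheta_s)_*\nu_\cT\,ds\le3N\bar\mu$.
\item Let $(\gamma,u,\omega)$ be in the support of $\nu$. Then $\omega(0)=\gamma(u)$, the path $\omega$ is regular on $(-\infty,0]$, and for $t\ge0$
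$$
\dist(\omega(-t),\hG)\ge e^{-C_0(t+1)},\qquad \sup_\D\big|(H^t_{\omega(-t)})^{-1}\circ\pi_{\omega(0)}\circ\gamma\big|\le C\sqrt\delta\,e^{-\theta t/3}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from Proposition~\ref{pr.good} and Lemma~\ref{le.lln}. The second holds for each $i$, since the intervals $[t_k,t_k+1]$ are disjoint, and it passes to the limit.

For the third, note that $0$ is not a jump time, since $\gamma(u)$ is free. When $-t$ is not a jump time of $\omega$, the inequalities are limits of (G2) and \eqref{eq.back}, by Montel's theorem. They extend to jump times by right continuity. In particular, $\omega$ avoids $\Gamma$ in the past. If it crossed some $\Sigma_a$ or $\Sigma'_a$ without jumping, the approximating paths would do the same, and they are regular.
\end{proof}

\subsection{Slow recurrence and charts}

A linear bound on the logarithmic distance to $\Gamma$ improves by itself to a sublinear one. This is the mechanism behind Tanny's zero-one law \cite{Ta74}.

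\begin{lemma}\label{le.tempered}
For $\nu$-almost every $(\gamma,u,\omega)$, the path $\omega$ is regular on $\R$. It is Birkhoff generic in both time directions, and Oseledets regular for $DH$, with respect to an ergodic measure $\mu_\omega$. Moreover,
\begin{equation}\label{eq.tempered}
\dist(\omega(t),\Gamma)\ge e^{-o(|t|)}\qquad\text{and}\qquad|X(\omega(t))|\ge e^{-o(|t|)}\qquad\text{as }t\to\pm\infty .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{le.limit}(2), an invariant set of full $\bar\mu$-measure has full $\nu_\cT$-measure. Let $\Omega$ be the union of the sets $\vartheta_s(\operatorname{supp}\nu_\cT)$, for $0\le s\le1$. The ergodic component of $\bar\mu$-almost every point of $\Omega$ gives positive mass to $\Omega$. Hence $\nu_\cT$-almost every $\omega$ is generic for a component $\mu_\omega$ with $\mu_\omega(\Omega)>0$, and visits $\Omega$ with that frequency in both time directions.

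It follows that, for each $t$, there is $t'\ge t$ with $\vartheta_{t'}\omega\in\operatorname{supp}\nu_\cT$ and $t'-t=o(|t|)$. Lemma~\ref{le.limit}(3), applied at time $t'$, gives regularity and the first estimate. The second follows from $|X(\omega(t'))|\ge\delta_2/2$ and \eqref{eq.Lambda}. Finally, $\mu_\omega$ gives no mass to equilibria and $DH^1$ is bounded with bounded inverse, so Oseledets' theorem applies.
\end{proof}

We call the triples in Lemma~\ref{le.tempered} \emph{typical}. The same argument shows that $\mu_\omega$-almost every path is regular. Since a regular path is determined by $\omega(0)$, we identify $\mu_\omega$ with an ergodic $Y$-invariant measure on $M$. By \eqref{eq.tempered}, its Lyapunov exponents are $0$ and the two exponents of $DH$.

Let $(\gamma,u,\omega)$ be typical. By Lemma~\ref{le.limit}(3) and Cauchy's estimate, the backward holonomy images of $\gamma(u')$ have norm at most $Ce^{-\theta t/3}|u'-u|$. This has two consequences.

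First, the normal component of $\gamma'(u)$ belongs to the sum $E^+$ of the Oseledets spaces with positive exponent. In particular $E^+\ne0$.

Second, by \eqref{eq.tempered} and \eqref{eq.follow}, the point $\gamma(u')$ follows $\omega$ for all negative times when $u'$ is close to $u$. If $(\gamma,u',\omega')$ is also typical, then uniqueness of regular paths shows that $\omega'$ and $\omega$ have the same backward averages. So $\mu_{\omega'}=\mu_\omega$. On each curve $\gamma$, the measure $\mu_\omega$ therefore takes only countably many values.

Choose $\kappa=\kappa(\mu_\omega)>0$ small, with all nonzero exponents greater than $2\kappa$ in modulus, and put $\varepsilon=\kappa/1000$. Write $g_k=H^1_{\omega(k)}$. The Oseledets--Pesin reduction \cite{BP07} and the uniform bounds \eqref{eq.Lambda} give, for almost every $\omega$, an integer $\ell$ and norms $\|\cdot\|_k$ on $\cN_{\omega(k)}$ with these properties:
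\begin{enumerate}
\item[(C1)] $|v|\le\|v\|_k\le\ell e^{\varepsilon|k|}|v|$, and $\|v\|_k$ is the maximum of the norms of the Oseledets components of $v$;
\item[(C2)] $Dg_k(0)$ multiplies norms in an Oseledets space of exponent $\lambda$ by a factor between $e^{\lambda-\varepsilon}$ and $e^{\lambda+\varepsilon}$;
\item[(C3)] on the \emph{boxes} $\{\|v\|_k\le\ell^{-1}e^{-\varepsilon|k|}\}$, the maps $g_k^{\pm1}$ differ from their linear parts by $\varepsilon$-Lipschitz maps, and their derivatives are $C\ell e^{\varepsilon|k|}$-Lipschitz.
\end{enumerate}
By \eqref{eq.tempered}, we can enlarge $\ell$ so that, in addition:
\begin{enumerate}
\item[(C4)] vectors in the boxes satisfy \eqref{eq.follow}, and $|X(\omega(k))|\ge\ell^{-1}e^{-\varepsilon|k|}$.
\end{enumerate}

A \emph{block} is a curve $\gamma\in\cC$ with a set $B\subset[-1,1]$ of positive length, whose points give typical triples with a common measure $\mu$ and a common $\ell$. By Lemma~\ref{le.limit}(1) and the countability just proved, $\nu$-almost every $(\gamma,u)$ belongs to a block. In the next two lemmas, constants may depend on the block.

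\subsection{Hyperbolicity}

\begin{lemma}\label{le.hyperbolic}
The measure of a block is hyperbolic.
\end{lemma}

\begin{proof}
We use the counting behind Ruelle's inequality for the reversed system. Suppose that neither exponent is negative. Then $g_k^{-1}$ is $e^{2\varepsilon}$-Lipschitz on the boxes.

Given a large $n$, choose for each $y\in\gamma(B)$ an integer $n'\in[n,n+\tau_0]$ at which $Y_{n'}(y)$ is free. Sort the points by $n'$ and by the position of $Y_{n'}(y)$ in a partition of $M$ into $Ce^{24\varepsilon n}$ sets of diameter $e^{-8\varepsilon n}$.

Let $y,y'$ be in the same class, and use the charts along the path of $y$. By (C1) and (C4), the vector $v_{n'}=\pi_{Y_{n'}(y)}(Y_{n'}(y'))$ satisfies $\|v_{n'}\|_{n'}\le Ce^{-6\varepsilon n}$. By induction, its backward images satisfy $\|v_k\|_k\le Ce^{-4\varepsilon n}$ for $0\le k\le n'$, and so they remain in the boxes.

The regular path through $Y_{n'}(y')$ is unique. It therefore follows the path of $y$ back to time $0$, with a total lag tending to zero as $n\to\infty$. Thus $y'$ is close to $y$ and $v_0=\pi_y(y')$. Both points lie on $\gamma$, whose projected tangent is in $E^+$. For large $n$, the $E^+$ component of $v_0$ is consequently its largest component.

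By (C2) and (C3), this property persists under the maps $g_k$, and the norm grows by at least $e^\kappa$ at each step. So $|y-y'|\le Ce^{-\kappa n}$. Hence $|B|\le Ce^{(24\varepsilon-\kappa)n}\to0$, a contradiction.
\end{proof}

\subsection{Basins}

The next lemma is the part of the absolute continuity of stable holonomy that we need. We give the usual covering argument, as in \cite{BP07,KS86}, because the integrability assumptions of \cite{KS86} are not available here.

\begin{lemma}\label{le.ac}
Let $(\gamma,B)$ be a block with measure $\mu$. There is $C$ with the following property. Let $\gamma^*$ be a holomorphic curve on $\D$, real on the real axis, for which $d=\sup_{|z|\le2}|\gamma^*-\gamma|$ is small enough. Then the parameters $u$ within $Cd$ of $B$ such that $\gamma^*(u)\in\cB_\mu$ form a set of length at least $|B|/C$.
\end{lemma}

\begin{proof}
Let $y\in\gamma(B)$, and work in the charts along its path. Shrink all boxes by a fixed factor. The projections of $\gamma$ and $\gamma^*$ then cross the initial box as graphs over $E^+$, with slope at most $1/2$ and bounded second derivative. Let $W_k$ and $W_k^*$ be their graph transforms, obtained by applying $g_0,g_1,\dots$ and restricting to the box at each step.

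By (C2) and (C3), these are graphs across the boxes, with slopes at most $1/2$ and second derivatives at most $Ce^{\varepsilon k}$. Distances along them are expanded by at least $e^{\kappa}$ at each step. So there is a unique point $h(y)$ on $\gamma^*$ whose images $z_k$ belong to $W^*_k$ for all $k\ge0$. The stable component of $z_k$ must dominate the unstable one. Thus $\|z_k\|_k\le Cde^{-3\kappa k/2}$. The slopes of $W_k^*$ at $z_k$ are contracted by $e^{-2\kappa}$ at each step, up to an error $Ce^{\varepsilon k}\|z_k\|_k$, so they are at most $Ce^{-\kappa k}$. By (C4), the trajectory of $h(y)$ follows that of $y$. Hence $h(y)\in\cB_\mu$, and $|h(y)-y|\le Cd$.

Let $D_n$ be the expansion of $DH^n_y$ along $E^+$, and put $\rho_n=e^{-\kappa n/2}/D_n$. The estimates above are summable in $k$, even after multiplication by the chart constants. So the expansion along $W_0^*$ at $z_0$, over $n$ steps, is comparable to $D_n$. Also, an arc of length $O(e^{-\kappa n/2})$ in $W_n$ or $W_n^*$ has preimages of length $O(e^{(\varepsilon-\kappa/2)n})$ in all earlier graphs. The distortion along it is therefore bounded. In particular, the arc $\Delta_n(y)\subset\gamma^*$ of radius $\rho_n$ about $h(y)$ has its $k$th image within $Ce^{(\varepsilon-\kappa/2)n}$ of $z_k$ for $k\le n$, and within $Ce^{-\kappa n/2}$ of $z_n$ for $k=n$.

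We claim that, for large $n$,
\begin{equation}\label{eq.cover}
y'\in\gamma(B),\ \ h(y')\in\Delta_n(y)\quad\Longrightarrow\quad|y'-y|\le C\rho_n .
\end{equation}
Indeed, $h(y')$ follows $y$ up to time $n$, and it follows $y'$ for all positive times. Both time lags are bounded. So the holonomy images of $y'$ and $h(y')$ along the path of $y$ are within $Cde^{-\kappa k}$ of each other, for $k\le n$. If $d$ is small, the images of $y'$ stay in the boxes. They start on $W_0$, so they lie on $W_k$. The last of them has norm at most $Ce^{-\kappa n/2}$, and bounded distortion gives \eqref{eq.cover}.

Finally, let $U$ be an open subset of the curve $\gamma^*$ containing $h(\gamma(B))$. Cover $h(\gamma(B))$ by arcs $\Delta_n(y)\subset U$ with $n$ large, and extract a countable subcover of bounded multiplicity, by Besicovitch's lemma. By \eqref{eq.cover}, we have $|B|\le C|U|$. So $h(\gamma(B))$ has outer length at least $|B|/C$.
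\end{proof}

\begin{proposition}\label{pr.srb}
For $\nu$-almost every $(\gamma,u,\omega)$, the measure $\mu_\omega$ is one of the measures $\mu^j$.
\end{proposition}

\begin{proof}
It is hyperbolic by Lemma~\ref{le.hyperbolic}. Apply Lemma~\ref{le.ac} to all small translates of $\gamma$ in $\R^3$. Fubini's theorem shows that $\mu_\omega$ is physical. In particular, $\mu_\omega$ takes only countably many values, up to a $\nu$-null set.

Let $\mu$ be a value taken on a set of positive measure, and let $\nu'$ be the restriction of $\nu$ to that set. The restriction of $\bar\mu$ to the paths generic for $\mu$ is a multiple of $\mu$. By Lemma~\ref{le.limit}(2), the nonzero measure
$$
\zeta=\int\!\!\int_0^1\delta_{X_s(\gamma(u))}\,ds\,d\nu'(\gamma,u,\omega)
$$
is therefore absolutely continuous with respect to $\mu$.

By Lemma~\ref{le.limit}(1), $\zeta$ is an integral of measures absolutely continuous on the surfaces $X_{[0,1]}(\gamma([-1,1]))$. Near each typical point, $\gamma$ follows the path of that point backwards, at exponentially decreasing distance. So each of these surfaces is covered, up to a null set for its measure, by countably many open subsets of weak unstable manifolds.

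The same property holds for the images $(Y_t)_*\zeta$, since $Y_t$ is almost everywhere a local diffeomorphism preserving those manifolds. By ergodicity, $\mu$ is absolutely continuous with respect to a convex combination of these images, taken over all rational $t\ge0$. Hence $\mu$ is a $u$-Gibbs measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.main}]
Since $\nu\ne0$, we can choose a block $(\gamma,B)$ whose measure is some $\mu^j$, together with a density point $u_*\in(-1,1)$ of $B$, so that $(\gamma,u_*)$ is in the support of the marginal of $\nu$. Replace $B$ by its intersection with a small interval about $u_*$, at positive distance from $\pm1$ and of radius less than $\delta_3/2$.

By Lemma~\ref{le.ac}, there are $c_*>0$ and an open neighbourhood $O$ of $(\gamma,u_*)$ such that every $(\gamma^*,u)\in O$ satisfies
$$
\big|\{u'\in[-1,1]:\ |u'-u|\le\delta_3,\ \ \gamma^*(u')\in\cB_{\mu^j}\}\big|\ge c_* .
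$$
The marginal of $\nu$ gives positive mass to $O$. So, for arbitrarily large $i$, there is a good time $k\in[\beta n_i,n_i]$ of $\xi_i$ with $(\gamma_k,u_k)\in O$.

By (G3), the trajectories starting from $\gamma_0^{(i)}(J_k)$ do reach the corresponding points of $\gamma_k$. A proportion at least $c_*/2$ of the parameters in $J_k$ thus gives points of $\cB_{\mu^j}$. This contradicts \eqref{eq.density} when $i\ge j$ and $i>2/c_*$, and proves the first assertion of the theorem. The last assertion follows by letting $M$ increase to $\R^3$ and $\chi$ decrease to $0$ along sequences.
\end{proof}

\section{Lorenz flows and maps of the plane}

\begin{proof}[Proof of Theorem~\ref{th.lorenz}]
The function $V=rx_1^2+\sigma x_2^2+\sigma(x_3-2r)^2$ satisfies
$$
\dot V=-2\sigma\,(rx_1^2+x_2^2+bx_3^2-2brx_3).
$$
Hence $|\dot V|\le C(1+V)$, and $X$ is complete. Every trajectory of $Y$ eventually enters, and then remains in, a fixed sublevel set $M$ of $V$ containing $\Sigma\cup\Sigma'$. The determinant of $DX$ is $b\sigma(r-1)$ at the origin and $-2b\sigma(r-1)$ at the other equilibria, when these exist. So (A1) holds.

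Shrink $S$ and put $S'=X_{t_0}(S)$, with $t_0$ smaller than all return times of $S$. Then (A2) and (A3) hold. An orbit returning to $\Sigma'$ met $\Sigma$ exactly $t_0$ time units earlier, which gives (A4). The first item now follows from Theorem~\ref{th.main} and Lemma~\ref{le.apriori}.

For the second item, the return map of $Y$ to $\Sigma$ is $F\circ\psi$, and its flight time is $R\circ\psi-t_0$. A vector in the cone is thus expanded by at least $e^{ct}$ over returns of total duration $t$. By transversality, the derivative of the iterated return map is bounded by a constant times that of the semiflow. So $\lambda\ge c$ at almost every point whose trajectory meets $\Sigma$, and we apply the first item with $\chi=c/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.maps}]
Take $X=\partial/\partial x_3$, the impulsive region $\Sigma\times\{1\}$ and the impulse $\varphi(z,1)=(f(z),0)$. Conditions (A1)--(A4) hold. On $M=\Sigma\times[0,1]$, the semiflow is the suspension of $f$ with constant roof $1$. For $0\le s<1$, the exponent $\lambda(z,s)$ is the positive part of the upper exponent of $z$.

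The measures given by Theorem~\ref{th.main} have the form $\mu\times ds$, with $\mu$ ergodic for $f$. Their weak unstable manifolds are locally products of unstable manifolds of $f$ with intervals. So each $\mu$ is a hyperbolic $u$-Gibbs measure. Testing with observables that depend only on $z$ shows that, if $(z,s)$ is in the basin of $\mu\times ds$, then $z$ is in the basin of $\mu$. Fubini's theorem completes the proof.
\end{proof}

\end{document}
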